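\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\allowdisplaybreaks[3]
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator\cov{cov}

\begin{document}
\title[Exact swelling exponents]{Exact swelling exponents for self-repelling random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give each self-intersection $S_i=S_j$ of simple random walk on $\Z^d$, $d\le3$, the energy $\beta|i-j|^{-p}$. For small $\beta$ and all $p$ in an interval below $(4-d)/2$, we prove that the end-to-end distance has order $n^{(2-p)/d}$, as conjectured by Caracciolo, Parisi and Pelissetto. At $p=(4-d)/2$ we obtain the logarithmic correction, with its constant, and a central limit theorem. We prove analogous results in $d\ge5$ for the repulsion $|x|^{-\lambda}$ with $\lambda$ close to $4$, including the Coulomb chain in six dimensions.
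\end{abstract}
\maketitle

\section{Introduction}
Let $S_0=0$, $S_n=X_1+\dots+X_n$ be simple random walk on $\Z^d$, and let $V_n=\sum_{i,j\le n}\one_{S_i=S_j}$ count its self-intersections. Much of the interest in $V_n$ comes from polymer physics. In the Edwards and Domb--Joyce models a path has weight $\re^{-\beta V_n}$, and the cumulants of $V_n$ give the expansion of the free energy in $\beta$. In the plane the variance of $V_n$ has order $n^2$, and Deligiannidis and Utev~\cite{DU} found its asymptotics for general aperiodic centred walks of finite variance. So the repulsion is first felt when $n$ is about $1/\beta$. The question behind such calculations is what happens for much larger $n$. There the expansion is of no use, and the walk is expected to swell to a size $n^\nu$ with $\nu>1/2$.

We answer this question for two families of polymers with energy
\begin{equation}\label{energy}
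W_n=\beta\sum_{1\le i<j\le n}(j-i)^{-p}\,U(S_j-S_i).
\end{equation}

The first is the {\sl elastic} polymer, where $U(x)=\one_{x=0}$. For $p=0$ it is the Domb--Joyce model. Caracciolo, Parisi and Pelissetto~\cite{CPP} conjectured that
$$\nu=\max\Big\{\frac12,\ \min\Big\{\nu_{\rm SAW},\frac{2-p}{d}\Big\}\Big\},$$
where $\nu_{\rm SAW}$ is the exponent of self-avoiding walk; see also \cite{HK} and \cite[Chap.~5]{dH}. Van der Hofstad, den Hollander and Slade~\cite{HHS} proved diffusive behaviour for $p>(4-d)/2$ and small $\beta$ by the lace expansion. Kennedy~\cite{Ken} proved ballistic behaviour for $d=1$, $p\le1$ and large $\beta$. We know of no earlier result, in any dimension, which finds the exponent in the intermediate regime or the correction at the threshold $p=(4-d)/2$.

The second is the uniformly {\sl charged} polymer, where $p=0$ and $U(x)$ decays like $|x|^{-\lambda}$. The prediction is $\nu=2/\lambda$ for $2<\lambda<4$ in high dimensions \cite{PVG,BMPY}. We know of no proof for any such $\lambda$.

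In this paper we prove both predictions on an interval below the threshold, for small $\beta$. The exponent is obtained exactly, and the estimates hold for every fixed length $n$. For comparison, renormalisation group methods have given the logarithmic correction to the susceptibility of weakly self-avoiding walk on $\Z^4$ \cite{BBS}, and exponents of walks with long jumps to first order in the distance from the critical dimension \cite{Slade}. Those results concern generating functions.

We switch on the interaction one time scale after another, as Westwater~\cite{West} and Bolthausen~\cite{Bolt} did for the three-dimensional polymer measure, and as in the induction on the memory of Brydges and Spencer~\cite{BS}. At each scale the walk is a Markov chain of blocks, to which we apply Nagaev's spectral method \cite{Nag,HH}. The new ingredient is a pointwise upper bound on the transfer kernel by a kernel of rank one. Repulsion cannot destroy such a bound, and iteration improves it. So it can be carried through infinitely many scales although the effective coupling does not tend to zero.

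Section~2 states the results. Section~3 develops the induction and treats the swollen regime, and Section~4 treats the threshold.

\section{Main results}
Let $Q_n$ be the law with density proportional to $\re^{-W_n}$ with respect to simple random walk, and let $E_n$ be its expectation. Time $0$ is omitted from \eqref{energy} for convenience: $Q_n$ is the usual polymer of $n-1$ steps, preceded by one free step. We treat two cases.
\begin{enumerate}
\item[(E)] $d\in\{1,2,3\}$, $U(x)=\one_{x=0}$ and $p=2-d/2-\eps$. Here we put $\lambda=d$ and $w=(2\pi)^{-d/2}$.
\item[(C)] $d\ge5$, $p=0$, $U(x)=(1\vee|x|)^{-\lambda}$ and $\lambda=4-2\eps$. Here we put $w=2^{-\lambda/2}\Gamma(\frac{d-\lambda}{2})/\Gamma(\frac d2)$.
\end{enumerate}
In both cases $\eps=2-p-\lambda/2$ measures the distance from the threshold.

\begin{theorem}\label{exponent}
There are $\beta_0,\eps_0>0$, depending only on $d$, with the following property. Let $0<\beta\le\beta_0$ and $0<\eps\le\eps_0$, and put
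$$\nu=\frac{2-p}{d}\ \text{ in case (E)},\qquad \nu=\frac2\lambda\ \text{ in case (C)}.$$
Then $n^{-2\nu}E_n|S_n|^2$ is bounded away from $0$ and $\infty$, and
$$\lim_{K\to\infty}\liminf_{n\to\infty}Q_n\big(K^{-1}n^\nu\le|S_n|\le Kn^\nu\big)=1 .$$
\end{theorem}

This follows from a formula which is valid for all lengths and on both sides of the threshold. Define
$$\Sigma(n)=\Big(1+\kappa\beta\,\frac{n^\eps-1}{\eps}\Big)^{1/\lambda},\qquad \kappa=\tfrac12\lambda^2d^{\lambda/2-1}w,$$
where $(n^\eps-1)/\eps$ means $\log n$ if $\eps=0$.

\begin{theorem}\label{main}
For every $\delta>0$ there are $\beta_0,\eps_0>0$ such that, for $0<\beta\le\beta_0$, $|\eps|\le\eps_0$ and all $n\ge1$,
$$1-\delta\le\frac{E_n|S_n|^2}{n\Sigma(n)^2}\le1+\delta,\qquad
\max_xQ_n(S_n=x)\le C\big(n\Sigma(n)^2\big)^{-d/2},$$
where $C$ depends only on $d$.
\end{theorem}

At the threshold we obtain an exact asymptotic.

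\begin{theorem}\label{clt}
Let $\eps=0$ and let $\beta>0$ be sufficiently small. Then
$$E_n|S_n|^2\sim n(\kappa\beta\log n)^{2/\lambda},\qquad n\to\infty,$$
and the law of $S_n/(E_n|S_n|^2/d)^{1/2}$ under $Q_n$ converges to the standard normal law on $\mathbb R^d$.
\end{theorem}

For example, $E_n|S_n|^2\sim(\beta/\pi)\,n\log n$ for the planar elastic polymer with $p=1$, and $E_n|S_n|^2\sim n(6\beta\log n)^{1/2}$ for the Coulomb chain in $\Z^6$.

\begin{remark}
The function $\Sigma$ solves $\rd\Sigma^\lambda/\rd\log n=\kappa\beta n^\eps$. This is the self-consistent first-order calculation familiar to physicists. Swelling reduces the effective coupling $\beta n^\eps\Sigma^{-\lambda}$, which for $\eps>0$ settles at a value of order $\eps$. A relative error in the amplitude of $\Sigma$ does not affect the exponent, and this is why $\nu$ can be found exactly. Our argument needs the coupling to be small. It does not cover the whole conjectured interval, nor $p=0$ in $d\le3$, and for $\eps>0$ we do not identify a scaling limit.
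\end{remark}

\section{Proofs of Theorems~\ref{exponent} and \ref{main}}
Throughout $|\eps|\le1/20$. Constants $c$, $C$ and those in $O(\cdot)$ depend only on $d$, unless a subscript says otherwise. Let $\bL$ be the lattice of points with even coordinate sum. For $D\ge1$ put
$$\varphi_D(x)=2(2\pi D^2)^{-d/2}\re^{-|x|^2/2D^2},\qquad \psi_D(x)=D^{-d}\re^{-|x|/D}.$$
Then $\varphi_D\le C\psi_D$, and in both cases
\begin{equation}\label{Ubound}
\sup_y\sum_x\psi_D(x)U(x+y)\le CD^{-\lambda}.
\end{equation}

A path is a finite sequence $b$ of steps, with length $|b|$ and displacement $S(b)$. Fix an even $\ell$ and cut the times $1,2,\dots$ into blocks of length $\ell$. Let $W^\ell$ be the energy \eqref{energy} restricted to pairs in the same block or in adjacent blocks. Let $Q_n^\ell$, $E^\ell_n$ and $c_n^\ell$ be the corresponding measure, expectation and partition function. By submultiplicativity $g=\lim_j(j\ell)^{-1}\log c^\ell_{j\ell}$ exists. Put
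$$\mu(b)=(2d)^{-|b|}\re^{-W^\ell(b)-g|b|},\qquad Z_n=\sum_{|b|=n}\mu(b)=c^\ell_n\re^{-gn}.$$

Let $\Omega$ be the set of paths of length $\ell$, which we also call blocks. For $a\in\Omega\cup\{\emptyset\}$ and $|b|\le\ell$, let $-\log J(a,b)$ be the energy between $a$ and $b$ when $b$ follows $a$. Thus $J=1$ if either path is empty. Define
$$J^i(a,b;x)=\sum J(a,c_1)\mu(c_1)J(c_1,c_2)\cdots\mu(c_{i-1})J(c_{i-1},b),$$
summed over $c_1,\dots,c_{i-1}\in\Omega$ of total displacement $x\in\bL$. Let $J^i(a,b)$ be the sum over $x$. We let $J$ act by $Jf(a)=\sum_{c\in\Omega}J(a,c)\mu(c)f(c)$ and $fJ(b)=\sum_{c\in\Omega}f(c)\mu(c)J(c,b)$. For $0\le r<\ell$ we have
\begin{equation}\label{Zformula}
Z_{j\ell+r}=\sum_{|b|=r}J^{j+1}(\emptyset,b)\mu(b).
\end{equation}

\subsection{A transfer operator lemma}
Two constants $\vartheta$ and $D_*$ will be fixed in Lemma~\ref{spectral}. Let $D\ge D_*$ and $P=\varphi_D+\vartheta\psi_D$. Consider positive functions $u$ on $\Omega\cup\{\emptyset\}$ and $v$ on paths of length at most $\ell$, both invariant under the symmetries of the cube. For them write
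$$\pi=uv\mu\ \text{ on }\Omega,\qquad \alpha_r=\sum_{|b|=r}v(b)\mu(b)\quad(0\le r<\ell).$$
We say that $\ell$ is {\sl $D$-regular} if $u$ and $v$ can be chosen so that, for all arguments,
\begin{enumerate}[(R1)]
\item $J^2(a,b;x)\le u(a)v(b)P(x)$;
\item $\pi\{c:S(c)=x\}\le P(x)$;
\item $Ju\le2u$ and $vJ\le2v$;
\item $Z_{3\ell+r}\ge(1-\vartheta)u(\emptyset)\alpha_r$.
\end{enumerate}
For a path longer than $\ell$, we evaluate $v$ on its first block. For $z=\zeta+\ri\theta\in\mathbb C^d$ write
$$G^m(a,b;x)=\frac{J^{2m}(a,b;x)}{u(a)v(b)},\qquad G^m_z(a,b)=\sum_x\re^{z\cdot x}G^m(a,b;x).$$

\begin{lemma}\label{spectral}
One can fix $\vartheta$, $D_*$ and integers $m_0,j_0$ so that the following holds whenever $\ell$ is $D$-regular. There are $\sigma>0$ with $0.9\le\sigma^2\ell/D^2\le1.1$, and invariant functions $0<h,h^*\le C$, with $\sum hh^*\pi=1$ and with $\sum h\pi$, $\sum h^*\pi$ in $[0.9,1.1]$, such that:
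\begin{enumerate}[(i)]
\item For $|z|\le1/(16D)$ and $m\ge1$,
$$G^m_z(a,b)=\Lambda(z)^m\Pi_z(a,b)+O(2^{-m}).$$
Here $\Lambda$ and $\Pi$ are analytic in $z$, $|\Lambda|\ge0.9$, $|\Pi_z|\le C$, $\Pi_0(a,b)=h(a)h^*(b)$, and $\log\Lambda(z)=\sigma^2\ell\,z\cdot z+O(D^4|z|^4)$.
\item For $m\ge m_0$, $x\in\bL$ and $\tilde D^2=(2m-1)\sigma^2\ell$,
$$G^m(a,b;x)=h(a)h^*(b)\varphi_{\tilde D}(x)+O(m^{-1/2})\psi_{\tilde D}(x).$$
\item The functions $\bar u=uh$ and $\bar v=vh^*$ satisfy $J\bar u=\bar u$ and $\bar vJ=\bar v$. Moreover $J^iu\le Cu$ and $vJ^i\le Cv$ for all $i$, and for $i\ge2$,
$$J^i(a,b)=\bar u(a)\bar v(b)+O(2^{-i/2})u(a)v(b).$$
\item We have $h(\emptyset)\ge\frac12$ and $\bar\alpha_r:=\sum_{|b|=r}\bar v(b)\mu(b)\ge\frac12\alpha_r$, and
$$Z_{j\ell+r}=\bar u(\emptyset)\bar\alpha_r\big(1+O(2^{-j/2})\big),\qquad j\ge1.$$
\item If $n\ge j_0\ell$ and $s<t\le n$ lie in different, non-adjacent blocks, then $E^\ell_nU(S_t-S_s)\le CD^{-\lambda}$.
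\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta$ be the Voronoi cell of the lattice dual to $\bL$, so that Fourier inversion on $\bL$ reads $2(2\pi)^{-d}\int_\Theta\rd\theta$. We take $\theta\in\Theta$ and $|\zeta|\le1/(8D)$. Until $\vartheta$ is fixed, constants do not depend on it. By Poisson summation, if $D_*$ is large depending on $\vartheta$,
$$\hat P(z):=\sum_{x\in\bL}\re^{z\cdot x}P(x)=\re^{D^2z\cdot z/2}+O(\vartheta),\qquad \sum_{x\in\bL}\re^{4|\zeta||x|}P(x)\le C.$$
On $L^2(\Omega,\pi)$ define
$$A_zf(a)=\sum_bG^1_z(a,b)\re^{z\cdot S(b)}f(b)\pi(b).$$
This formula also makes sense for $a=\emptyset$, and $|A_zf(a)|\le C\|f\|$ for every $a$. We have $G^m_z(\cdot,b)=A_z^{m-1}G_z^1(\cdot,b)$.

{\it The operator is close to rank one.}
The matrix $A_0$ is positive. By \eqref{Zformula} and the definition of $g$, its spectral radius is $1$. The Hilbert--Schmidt norm dominates the spectral radius, so (R1) gives
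$$1\le\sum_{a,b}G^1_0(a,b)^2\pi(a)\pi(b)\le\hat P(0)\sum_{a,b}G^1_0(a,b)\pi(a)\pi(b).$$
Since $G_0^1\le\hat P(0)$ and $\pi(\Omega)\le\hat P(0)=1+O(\vartheta)$, it follows that
\begin{equation}\label{deficit}
\pi(\Omega)=1+O(\vartheta),\qquad\sum_{a,b}\big(\hat P(0)-G^1_0(a,b)\big)\pi(a)\pi(b)=O(\vartheta).
\end{equation}
Apply Cauchy--Schwarz to the non-negative differences in (R1) and (R2). This gives
$$|G^1_z(a,b)-\hat P(z)|^2\le C\big(\hat P(0)-G^1_0(a,b)\big),\quad \sum_b\re^{z\cdot S(b)}\pi(b)=\hat P(z)+O(\vartheta^{1/2}).$$
Let $A^0_zf$ be the constant function $\re^{D^2z\cdot z/2}\sum_b\re^{z\cdot S(b)}f(b)\pi(b)$. One more application of Cauchy--Schwarz, with \eqref{deficit}, yields
\begin{equation}\label{rankone}
\|A_z-A^0_z\|=O(\vartheta^{1/4}).
\end{equation}
The operator $A_z^0$ has rank one, bounded norm, and trace $\re^{D^2z\cdot z}+O(\vartheta^{1/2})$.

{\it Proof of (i).}
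For $|z|\le1/(8D)$ this trace is within $1/20$ of $1$. So the resolvent of $A^0_z$ is uniformly bounded on the circle of radius $1/4$ about $1$ and on the circle of radius $1/2$ about $0$. For small $\vartheta$, \eqref{rankone} shows that $A_z$ has one simple eigenvalue $\Lambda(z)=\re^{D^2z\cdot z}+O(\vartheta^{1/4})$ inside the first circle. The rest of its spectrum lies inside the second circle and contributes $O(2^{-m})$ to $A_z^m$. The eigenvalue and its projection are analytic, and the projection is within $O(\vartheta^{1/4})$ of that of $A_z^0$. This gives the expansion of $G^m_z$.

At $z=0$ we have $\Lambda=1$. The Perron vectors $h,h^*$ can be normalised so that $\sum hh^*\pi=1$ and $\|h-1\|+\|h^*-1\|=O(\vartheta^{1/4})$. The equations
$$h(a)=\sum_bG^1_0(a,b)h(b)\pi(b),\qquad h^*(b)=\sum_ah^*(a)\pi(a)G^1_0(a,b)$$
extend them to shorter paths and show that they are bounded. Since $\Lambda$ has the symmetries of the cube, Cauchy's estimates give, for $|z|\le1/(16D)$,
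\begin{equation}\label{taylor}
\log\Lambda(z)=\sigma^2\ell\,z\cdot z+O(\vartheta^{1/4}D^4|z|^4),\qquad\sigma^2\ell=D^2(1+O(\vartheta^{1/4})).
\end{equation}

{\it Proof of (ii).}
Take $\zeta=x/(|x|\tilde D)$, or $\zeta=0$ if $x=0$. For $m\ge m_0$ we have $|\zeta|\le1/(64D)$, and
$$G^m(a,b;x)=2(2\pi)^{-d}\int_\Theta\re^{-z\cdot x}G^m_z(a,b)\rd\theta,\qquad|\re^{-z\cdot x}|=\re^{-|x|/\tilde D}.$$
Where $|z|\le1/(16D)$, part (i) and \eqref{taylor} give
$$\big|G^m_z(a,b)-h(a)h^*(b)\re^{\tilde D^2z\cdot z/2}\big|\le C(D|z|+mD^4|z|^4)\re^{-mD^2|\theta|^2/4}+C2^{-m}.$$
The integral of the right side over this region is $O(m^{-1/2}\tilde D^{-d})$.

Elsewhere $|\re^{D^2z\cdot z}|\le\re^{-c}$. Hence $\|(A^0_z)^m\|\le C\re^{-cm}$, and by \eqref{rankone} the same holds for $A_z$, with a smaller $c$, if $\vartheta$ is small. Parseval's identity with (R1) and (R2) gives $\int_\Theta\|A_z\|^2\rd\theta\le CD^{-d}$. As $|G^m_z|\le C\|A_z\|^2\|A_z^{m-4}\|$, this region contributes $O(\re^{-cm}D^{-d})$. Extending the Gaussian integral to $\mathbb R^d$ costs no more, and produces $\varphi_{\tilde D}(x)$.

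{\it Proof of (iii).}
On $\Omega$ the positive matrices $J$ and $J^2$ have the same Perron vectors, so $J\bar u=\bar u$ and $\bar vJ=\bar v$ there. The equations $J^2\bar u=\bar u$ and $\bar vJ^2=\bar v$ extend this to shorter paths. The other statements follow from (i) at $z=0$ for even $i$, and then from (R3) for odd $i$.

{\it Proof of (iv).}
Condition (R4) says that
$$\sum_{c\in\Omega}\pi(c)\,G^1_0(\emptyset,c)\Big(\alpha_r^{-1}\sum_{|b|=r}G^1_0(c,b)v(b)\mu(b)\Big)\ge1-\vartheta .$$
Each of the two functions of $c$ is at most $1+O(\vartheta)$, so each has $\pi$-integral at least $1-O(\vartheta)$. Since $h$ and $h^*$ are close to $1$ in $L^2(\pi)$, the two lower bounds follow for small $\vartheta$. We now fix $\vartheta$ and $D_*$. The formula for $Z$ comes from \eqref{Zformula} and (iii).

{\it Proof of (v).}
Choose a block $c_i$ strictly between those of $s$ and $t$, and fix all other steps. By (R1) and \eqref{Ubound}, the sum over $c_i$ is at most $CD^{-\lambda}u(c_{i-1})v(c_{i+1})$, where $c_{i+1}$ may be the final incomplete block. By (iii), the sums over the steps to the left and to the right are at most $Cu(\emptyset)$ and $C\alpha_r$. Now divide by $Z_n$ and use (iv).
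\end{proof}

\subsection{From one scale to the next}
The effective coupling at a $D$-regular scale is
$$\eta=\beta\ell^{2-p}D^{-\lambda}.$$
It is comparable to $\beta\ell^\eps\sigma^{-\lambda}$. In what follows $R_*$ is a large constant and $\eta_*(R)>0$ is small. We shall increase the former and decrease the latter finitely many times.

\begin{lemma}\label{step}
Let $\ell$ be $D$-regular, let $R\ge R_*$ be odd, and suppose that $\eta\le\eta_*(R)$. Put $\rho=R^{-1/6}$. Then $\ell'=R\ell$ is $D'$-regular, with $D'=\sigma\sqrt{\ell'}$ and
$$u'(a')=(\bar u+\rho u)(a),\qquad v'(b')=(\bar v+\rho v)(b).$$
Here $a$ is the last $\ell$-block of $a'$ and $b$ is the first $\ell$-block of $b'$, possibly empty or incomplete. Moreover $0\le(g-g')\ell'\le CR^2\eta\le1/10$.
\end{lemma}

\begin{proof}
Primes refer to the scale $\ell'$. The new energy $W'=W^{\ell'}-W^\ell$ is non-negative. It involves only pairs in non-adjacent $\ell$-blocks, with $\ell<t-s<2\ell'$. Jensen's inequality and Lemma~\ref{spectral}(v) give, for $n\ge j_0\ell$,
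\begin{equation}\label{jensen}
1\ge c_n^{\ell'}/c_n^\ell\ge\exp(-E^\ell_nW')\ge\exp(-CR\eta n/\ell).
\end{equation}
This proves the bound on $g-g'$. To get upper bounds we may therefore discard $W'$, at the cost of a factor $\chi=\re^{CR^2\eta}$ for each $\ell'$-block. Write $R=2m-1$, $u_1=\bar u+\rho u$ and $v_1=\bar v+\rho v$.

For (R1), Lemma~\ref{spectral}(ii) gives
$$J'^2(a',b';x)\le\chi u(a)v(b)G^m(a,b;x)\le\chi u_1(a)v_1(b)\big(\varphi_{D'}+Cm^{-1/2}\rho^{-2}\psi_{D'}\big)(x),$$
and $m^{-1/2}\rho^{-2}=O(\rho)$.

For (R2), the quantity to be bounded is at most
$$\chi\sum_{c,\tilde c}(h^*+\rho)(c)\,\pi(c)\,G^{m-1}\big(c,\tilde c;x-S(c)-S(\tilde c)\big)\,\pi(\tilde c)\,(h+\rho)(\tilde c).$$
Apply Lemma~\ref{spectral}(ii). A shift by $y$ multiplies $\psi_{D'}$ by at most $\re^{|y|/D'}$, and changes $\varphi_{D'}$ by at most $C(|y|/D')\re^{|y|/D'}\psi_{D'}$. Under $\pi$ the displacement has an exponential moment on the scale $D$. Replacing $m-1$ by $m$ in the variance costs $O(m^{-1})\psi_{D'}$. Hence the sum is $(1+O(\rho))\varphi_{D'}(x)+O(m^{-1/2})\psi_{D'}(x)$.

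For (R3), Lemma~\ref{spectral}(iii) gives $J^Ru\le C\bar u+C2^{-R/2}u\le Cu_1$. Therefore
$$J'u'\le\chi J^Ru_1=\chi(\bar u+\rho J^Ru)\le\chi(1+C\rho)u_1.$$
The bound on $v'J'$ is proved in the same way.

For (R4), let $0\le r'<\ell'$ and let $r$ be its remainder modulo $\ell$. By Lemma~\ref{spectral}(iii) and (iv),
$$\alpha'_{r'}\le\chi(\bar\alpha_r+C\rho\alpha_r)\le\chi(1+C\rho)\bar\alpha_r,\qquad u'(\emptyset)\le(1+2\rho)\bar u(\emptyset).$$
By \eqref{jensen} and $g'\le g$, we also have $Z'_{3\ell'+r'}\ge\re^{-CR^2\eta}(1-C2^{-R})\bar u(\emptyset)\bar\alpha_r$.

All the errors are $O(\rho+R^2\eta)$. Since $\varphi_{D'}\le C\psi_{D'}$, the four conditions hold when $R$ is large and $R^2\eta$ is small.
\end{proof}

To start the induction, fix an even $\ell_0$, depending only on $d$, such that $D_0=\sqrt{\ell_0/d}\ge D_*$ and simple random walk satisfies
$$\mathbb P(S_{\ell_0}=x)\le\varphi_{D_0}(x)+\tfrac12\vartheta\psi_{D_0}(x).$$
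This is possible by the local limit theorem and the Gaussian upper bound for the transition probabilities. At this scale $|g|\le2\beta\ell_0$, and all weights converge to those of simple random walk as $\beta\to0$, uniformly in $\eps$. So for small $\beta$ the scale $\ell_0$ is $D_0$-regular with $u=v=1$. The eigenvalue $\Lambda$ converges as well, and hence
\begin{equation}\label{start}
\sigma_0^2\to1/d\qquad\text{as }\beta\to0.
\end{equation}

Given odd integers $R_*\le R_0\le R_1\le\cdots$, put $\ell_{k+1}=R_k\ell_k$. We apply Lemma~\ref{step} for as long as $\eta_k\le\eta_*(R_k)$, and call the resulting scales a {\sl hierarchy}. A subscript $k$ refers to the scale $\ell_k$. Note that
\begin{equation}\label{Dratio}
R_k/2\le D_{k+1}^2/D_k^2\le2R_k.
\end{equation}

\subsection{Estimates inside a block}
For a run $I$ of consecutive $\ell_k$-blocks $c_1,\dots,c_N$, let $\Gamma^I_k$ be the measure
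$$v(c_1)\mu(c_1)J(c_1,c_2)\mu(c_2)\cdots\mu(c_N)u(c_N).$$
For a single block this is $\pi$. We use three properties.
\begin{enumerate}[(a)]
\item The mass of $\Gamma_k^I$ is at most $C$, and its marginal on a sub-run $I'$ is at most $C\Gamma_k^{I'}$. This is Lemma~\ref{spectral}(iii).
\item If $I$ has at most five $\ell_k$-blocks, then $\Gamma^I_k\le C\Gamma^I_{k-1}$. Indeed, in Lemma~\ref{step} we have $u'\le Cu$, $v'\le Cv$, $W'\ge0$ and $(g-g')\ell'\le1/10$.
\item The displacement over a run of $N$ blocks has $L^8(\Gamma_k^I)$ norm at most $CD_k\sqrt N$. For odd $N$ this follows from (R1), (R2) and Lemma~\ref{spectral}(ii). For even $N$, split off one block and use (a).
\end{enumerate}
Iterating (a) and (b) gives a fourth property.
\begin{enumerate}[(a)]
\setcounter{enumi}{3}
\item Let $j<k$ and $t-s\le4\ell_{j+1}$. The marginal of $\Gamma_k^I$ on the steps in $(s,t]$ is at most $C^{k-j}$ times that of $\Gamma_j^{I_j}$, where $I_j$ is the smallest run of $\ell_j$-blocks containing these steps.
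\end{enumerate}

\begin{lemma}\label{inside}
Let $\ell_0,\dots,\ell_k$ be a hierarchy.
\begin{enumerate}[(i)]
\item If $I$ has at most five blocks and $(s,t]\subset I$, then $\Gamma^I_k\big[|S_t-S_s|^2\big]\le CD_k^2$.
\item For any run $I$ and any two distinct non-adjacent blocks $c,\tilde c$ in it,
$$\Gamma^I_k\Big[\Big(\sum_{s\in c,\,t\in\tilde c}U(S_t-S_s)\Big)^2\Big]\le C_{R_k}\ell_k^4D_k^{-2\lambda}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Split $(s,t]$ into at most five $\ell_k$-blocks, at most two runs of at most $R_j$ blocks of length $\ell_j$ for each $j<k$, and two pieces shorter than $\ell_0$. By (c), (d) and Minkowski's inequality, the $L^2$ norm of $S_t-S_s$ is at most
$$CD_k+\sum_{j<k}C^{k-j}D_{j+1}.$$
By \eqref{Dratio} this is $O(D_k)$ if $R_*$ is large.

(ii) Let $c$ come first. Expand the square as a sum over $s,s'\in c$ and $t,t'\in\tilde c$. Apply (R1) to the block which follows $c$, and then use (a). Each term is at most $C(\pi\otimes\pi)[\mathcal E(y)]$, where $y=(S_{t'}-S_t)-(S_{s'}-S_s)$ and
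$$\mathcal E(y)=\sup_{y_0}\sum_xP(x)U(x+y_0)U(x+y_0+y).$$
In case (E) put $\gamma=d$. Then $\mathcal E(y)\le CD_k^{\gamma-2\lambda}\one_{y=0}$. In case (C) put $\gamma=7/2$ and $|x|_+=1\vee|x|$. Since $\gamma\le\lambda$,
$$U(x)U(x+y)\le C|y|_+^{-\gamma}\big(|x|_+^{\gamma-2\lambda}+|x+y|_+^{\gamma-2\lambda}\big),$$
and since $2\lambda-\gamma<d$ we get $\mathcal E(y)\le CD_k^{\gamma-2\lambda}|y|_+^{-\gamma}$.

Suppose that the larger of $|s-s'|$ and $|t-t'|$ lies in $[4\ell_j,4\ell_{j+1})$. The corresponding time interval contains three consecutive $\ell_j$-blocks. By (d), (R1) for the middle one, and (a), the law of $y$ has all point masses at most $C^{k-j}D_j^{-d}$. Its total mass is at most $C$. In both cases the term is therefore at most $C^{k-j}D_k^{-2\lambda}(D_k/D_j)^\gamma$, and there are $O(\ell_k^2\ell_{j+1}^2)$ such terms.

The remaining $O(\ell_k^2)$ terms have both differences less than $4\ell_0$, and each is at most $CD_k^{\gamma-2\lambda}$. By \eqref{Dratio} and $\gamma/2\le7/4$, the total is at most
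$$C\ell_k^4D_k^{-2\lambda}\Big(1+R_k^2\sum_{j<k}\prod_{i=j}^{k-1}CR_i^{-1/4}\Big).$$
The sum is bounded if $R_*$ is large.
\end{proof}

\subsection{The increment of the diffusion constant}
\begin{lemma}\label{flow}
Let $\ell_0,\dots,\ell_{k+1}$ be a hierarchy, and suppose that $|\eps|\le(\log R_k)^{-2}$. Then
$$d^{\lambda/2}\big(\sigma_{k+1}^\lambda-\sigma_k^\lambda\big)=\kappa\beta\ell_k^\eps\big(\log R_k+O(1)\big).$$
The constant in $O(1)$ does not depend on $R_k$.
\end{lemma}

\begin{proof}
We drop the subscript $k$, and use primes for $k+1$. Let $j$ be odd, with $\eta^{-1/10}\le j\le\eta^{-1/10}+2$, and let $T\in\{j\ell',3j\ell'\}$. Let $\mathbf P$ be the probability measure on paths of length $T$ proportional to $\mu$ times $v_1$ of the first $\ell$-block and $u_1$ of the last. Its normalising constant is $1+O(\rho)$, so $\mathbf P\le C\Gamma_k$. The probability measure $\mathbf P'$ proportional to $\re^{-W'}\mathbf P$ is the normalisation of $\Gamma_{k+1}$. By symmetry $S_T$ is centred under both. Let $M(T)$ and $M'(T)$ be the two expectations of $|S_T|^2$.

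\subsubsection*{Reduction to a covariance}
With $N=T/\ell$, Lemma~\ref{spectral}(i) shows that $\mathbf E\re^{z\cdot S_T}$ is proportional to
$$\Lambda(z)^{(N-1)/2}\big(B(z)+O((3/4)^N)\big).$$
Here $B$ is bounded and analytic, does not depend on $N$, and satisfies $|B|\ge1/2$ for $|z|\le c/D$. The same holds for $\mathbf P'$ at the scale $\ell'$. Take the Laplacian of the logarithm at $z=0$ and use Cauchy's estimates. The contribution of $B$ cancels in the difference, and we get
\begin{equation}\label{difference}
\begin{split}
M(3j\ell')-M(j\ell')&=2j\ell'd\sigma^2+O\big(D^2(3/4)^j\big),\\
M'(3j\ell')-M'(j\ell')&=2j\ell'd\sigma'^2+O\big(RD^2(3/4)^j\big).
\end{split}
\end{equation}

Put $Y=|S_T|^2-M(T)$. By (c), $\|Y\|_4\le C\sigma^2T$. By Lemma~\ref{inside}(ii), summed over pairs of blocks, $\|W'\|_2\le C_Rj\eta$. Since $|\re^{-x}-1+x|\le x^{3/2}$ for $x\ge0$, H\"older's inequality gives
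\begin{equation}\label{firstorder}
M'(T)-M(T)=\frac{\mathbf E[Y\re^{-W'}]}{\mathbf E\re^{-W'}}=-\cov\big(|S_T|^2,W'\big)+O_R\big(\sigma^2T(j\eta)^{3/2}\big).
\end{equation}
If $\eta_*(R)$ is small, the errors in \eqref{difference} and \eqref{firstorder} are at most $\eta\sigma^2T$.

\subsubsection*{A single pair of times}
Fix $s<t$ in non-adjacent blocks. Put $\tau=t-s$ and $q=\tau/\ell>1$, and let $\bL_\tau$ be the coset of $\bL$ with the parity of $\tau$. Define
$$F(z)=\frac{\mathbf E\big[\re^{z\cdot S_T}U(S_t-S_s)\big]}{\mathbf E\,\re^{z\cdot S_T}},\qquad
\Phi(z)=\sum_{x\in\bL_\tau}U(x)\re^{z\cdot x}\varphi_{\sigma\sqrt\tau}(x).$$
As $S_T$ is centred, $\Delta F(0)=\cov(|S_T|^2,U(S_t-S_s))$. We claim that, for a small constant $c$ and $|z|\le c/(D\sqrt q)$,
\begin{equation}\label{pair}
F(z)=\re^{-\sigma^2\tau z\cdot z/2}\Phi(z)+O\big((\rho+q^{-1/2})(\sigma^2\tau)^{-\lambda/2}\big).
\end{equation}

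Let $I=[i_0,i_1]$ be the smallest run of blocks which contains $s$ and $t$ and has odd endpoints. Thus $i_1-i_0=q+O(1)$. Sum out the blocks to the left of $I$ and divide by $\Lambda(z)^{(i_0-1)/2}$. The result has the form $v(c_{i_0})L_z(c_{i_0})$. By Lemma~\ref{spectral}(i), $L_z$ is bounded and analytic for $|z|\le1/(16D)$, and $L_0=h^*+O(\rho)$. Hence $L_z=h^*+O(\rho+D|z|)$. In the same way the blocks to the right give $u(c_{i_1})\tilde L_z(c_{i_1})$, with $\tilde L_z=h+O(\rho+D|z|)$. Therefore
$$F(z)=\frac{\Gamma^I\big[L_z\tilde L_z\re^{z\cdot S(I)}U(S_t-S_s)\big]}{\Gamma^I\big[L_z\tilde L_z\re^{z\cdot S(I)}\big]},$$
where $S(I)$ is the displacement over $I$.

The denominator, divided by $\Lambda(z)^{(i_1-i_0)/2}$, is bounded and analytic on the same ball and equals $1+O(\rho)$ at the origin. So it is bounded away from zero for $|z|\le c/(D\sqrt q)$, where it equals
$$\re^{\sigma^2\tau z\cdot z/2}\big(1+O(\rho+q^{-1/2})\big).$$

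If $q$ is bounded, it suffices to show that the numerator is $O(D^{-\lambda})$. Apply (R1) and \eqref{Ubound} to one block between $s$ and $t$. The exponential factors of the finitely many other blocks are controlled by H\"older's inequality, (a) and (R2).

For large $q$, single out the first three and the last three blocks of $I$. The $2m-1$ blocks between them have the kernel $G^m(a,b;\cdot)$, where $a=c_{i_0+2}$, $b=c_{i_1-2}$ and $2m=q+O(1)$. If these inner blocks have displacement $x$, then $S_t-S_s=x+y$, where $y$ depends only on the six outer blocks. Let $y'$ be the total displacement of the outer blocks. The numerator is the integral of
$$L_z\tilde L_z\,\re^{z\cdot y'}\sum_x\re^{z\cdot x}G^m(a,b;x)U(x+y)$$
against $\Gamma^{[i_0,i_0+2]}\otimes\Gamma^{[i_1-2,i_1]}$. The function $f(x)=\re^{z\cdot x}\varphi_{\tilde D}(x)$ satisfies
$$|f(x-y)-f(x)|\le C(|y|/\tilde D)\big(\psi_{\tilde D}(x)+\psi_{\tilde D}(x-y)\big),$$
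and $|z|\le1/(2\tilde D)$. By Lemma~\ref{spectral}(ii) and \eqref{Ubound}, the inner sum is
$$h(a)h^*(b)\Phi(z)+O\big(q^{-1/2}(1+|y|/D)(\sigma^2\tau)^{-\lambda/2}\big).$$
By Lemma~\ref{inside}(i), $y/D$ has a bounded second moment. By (R1) and (R2), $y'/D$ has a bounded exponential moment. So we may replace $L_z\tilde L_z\re^{z\cdot y'}$ by $h^*(c_{i_0})h(c_{i_1})$ within the error allowed in \eqref{pair}. Each of the two remaining integrals, of $h^*(c_{i_0})h(a)$ and of $h^*(b)h(c_{i_1})$, equals $\sum hh^*\pi=1$. This proves \eqref{pair}.

Cauchy's estimates applied to \eqref{pair} now give
\begin{equation}\label{paircov}
-\cov\big(|S_T|^2,U(S_t-S_s)\big)=K_\tau+O\big((\rho+q^{-1/2})(\sigma^2\tau)^{1-\lambda/2}\big),
\end{equation}
where
$$K_\tau=\sum_{x\in\bL_\tau}U(x)\varphi_{\sigma\sqrt\tau}(x)\big(d\sigma^2\tau-|x|^2\big).$$

\subsubsection*{Summation over pairs}
In case (E), $K_\tau$ equals $2\lambda w(\sigma^2\tau)^{1-\lambda/2}$ for even $\tau$ and $0$ for odd $\tau$. In case (C), $K_\tau$ is a Riemann sum. A standard normal vector $\xi$ has $\mathbb E|\xi|^{-\lambda}=w$ and $\mathbb E|\xi|^{2-\lambda}=(d-\lambda)w$. As $d-\lambda\ge0.9$ and $\sigma^2\tau\ge cq$, we obtain
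$$K_\tau=\lambda w(\sigma^2\tau)^{1-\lambda/2}\big(1+O(q^{-1/4})\big).$$

The energy $W'$ contains all $T-\tau$ pairs at distance $\tau$ when $2\ell\le\tau\le\ell'$. It contains at most $T$ such pairs when $\ell<\tau<2\ell$ or $\ell'<\tau<2\ell'$, and no others. Multiply \eqref{paircov} by $\beta\tau^{-p}$ and sum. We have $1-p-\lambda/2=\eps-1$ and $\rho\log R=O(1)$, and the hypothesis on $\eps$ gives
$$\sum_{2\ell\le\tau\le\ell'}\tau^{\eps-1}=\ell^\eps\big(\log R+O(1)\big).$$
It follows that
$$-\cov\big(|S_T|^2,W'\big)=T\lambda w\beta\sigma^{2-\lambda}\ell^\eps\big(\log R+O(1)\big).$$
Combining this with \eqref{difference} and \eqref{firstorder},
$$\frac{\sigma'^2}{\sigma^2}=1+\frac{\lambda w}{d}\,\beta\ell^\eps\sigma^{-\lambda}\big(\log R+O(1)\big).$$
Raise this to the power $\lambda/2$. The quadratic term is absorbed in the error if $\eta(\log R)^2\le1$, and the lemma follows from the definition of $\kappa$.
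\end{proof}

\subsection{Return to the full interaction}
\begin{lemma}\label{full}
Let $\ell=\ell_k$ belong to a hierarchy, and let $j=\lfloor n/\ell\rfloor$. As $j\to\infty$ and $j^2\eta_k\to0$, uniformly in all other parameters, the law of $S_n/(\sigma_k\sqrt n)$ under $Q_n$ converges to the standard normal law, and $E_n|S_n|^2\sim d\sigma_k^2n$. If $j$ is large and $j^2\eta_k$ is small, then $\max_xQ_n(S_n=x)\le C(\sigma_k^2n)^{-d/2}$.
\end{lemma}

\begin{proof}
Lemma~\ref{spectral}(v) gives $E^\ell_n(W_n-W^\ell)\le Cj^2\eta$. By Jensen's inequality,
\begin{equation}\label{dominate}
Q_n\le\re^{Cj^2\eta}Q_n^\ell .
\end{equation}
In particular the two measures are close in total variation.

Choose $n'=(2m-1)\ell$ with $2\ell\le n-n'<4\ell$, and let $r=n-j\ell$. The paths with $S_{n'}=x$ whose last $n-n'$ steps form a given path $b$ have total weight $u(\emptyset)G^m(\emptyset,b;x)v(b)\mu(b)$. By Lemma~\ref{spectral}(iii), $\sum_b\bar v(b)\mu(b)=\bar\alpha_r$ and $\sum_bv(b)\mu(b)\le C\alpha_r$. Parts (ii) and (iv) of that lemma then give
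$$Q^\ell_n(S_{n'}=x)=\varphi_{\sigma\sqrt{n'}}(x)+O(j^{-1/2})\psi_{\sigma\sqrt{n'}}(x),\qquad x\in\bL.$$
They also give $\max_xQ^\ell_n(S_n=x)\le C(\sigma^2n)^{-d/2}$. By \eqref{dominate}, this proves the last assertion, and it proves the first two with $S_{n'}$ in place of $S_n$.

It remains to show that $E_n|S_n-S_{n'}|^2\le CD^2$, since $D^2=o(\sigma^2n)$. The law of $(X_2,\dots,X_n)$ under $Q_n$ is invariant under reversal. So $S_n-S_{n'}$ has the law of $S_t-S_1$, where $t=n-n'+1\in(2\ell,4\ell]$. By \eqref{dominate} we may estimate this under $Q^\ell_n$. Applying (R1) to the first block gives $E^\ell_n|S_\ell|^2\le CD^2$. By Lemma~\ref{spectral}(iii) and (iv), the marginal of $Q_n^\ell$ on the second, third and fourth blocks is at most $C\Gamma_k$. Hence Lemma~\ref{inside}(i) gives $E_n^\ell|S_t-S_\ell|^2\le CD^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
From the definition of $\Sigma$,
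\begin{equation}\label{smallcoupling}
\beta n^\eps\Sigma(n)^{-\lambda}\le C(\beta+|\eps|),\qquad n\ge1.
\end{equation}
Let $0<\delta_1<1/2$. We take all $R_k$ equal to one odd $R$, large depending on $\delta_1$, and then take $\beta$ and $|\eps|$ small depending on $R$ and $\delta_1$. We claim that the hierarchy is infinite and that
\begin{equation}\label{track}
\big|d^{\lambda/2}\sigma_k^\lambda-\Sigma(\ell_k)^\lambda\big|\le\delta_1\Sigma(\ell_k)^\lambda,\qquad k\ge0.
\end{equation}

For $k=0$ this follows from \eqref{start}. Suppose that it holds at $k$. Then \eqref{smallcoupling} gives
\begin{equation}\label{etasmall}
\eta_k\le C(\beta+|\eps|)\le\eta_*(R),
\end{equation}
so the hierarchy extends to $k+1$. We have
$$\Sigma(\ell_{k+1})^\lambda-\Sigma(\ell_k)^\lambda=\kappa\beta\ell_k^\eps\,\frac{R^\eps-1}{\eps}=\kappa\beta\ell_k^\eps\big(\log R+O(1)\big).$$
By Lemma~\ref{flow}, the increment of $d^{\lambda/2}\sigma_k^\lambda$ is this positive number times $1+O(1/\log R)$. For large $R$ the factor is within $\delta_1$ of $1$, and \eqref{track} holds at $k+1$.

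Now fix a large $j_*$. For $n\ge j_*\ell_0$, choose $k$ with $j_*\ell_k\le n<j_*R\ell_k$. By \eqref{etasmall}, $(j_*R)^2\eta_k$ is as small as we wish when $\beta$ and $|\eps|$ are small. So Lemma~\ref{full} applies, and $E_n|S_n|^2/(d\sigma_k^2n)$ is within $\delta_1$ of $1$. By \eqref{smallcoupling},
$$0\le\log\Sigma(n)-\log\Sigma(\ell_k)\le C(\beta+|\eps|)\log(j_*R),$$
which is also small. With \eqref{track} and a small enough $\delta_1$, this proves both assertions for $n\ge j_*\ell_0$. For $n<j_*\ell_0$ they hold for small $\beta$, because $Q_n$ converges to simple random walk and $\Sigma(n)\to1$ as $\beta\to0$.\qed

\subsection{Proof of Theorem~\ref{exponent}}
Apply Theorem~\ref{main} with $\delta=1/2$. For $\eps>0$,
$$n\Sigma(n)^2\sim(\kappa\beta/\eps)^{2/\lambda}\,n^{1+2\eps/\lambda},\qquad 1+\frac{2\eps}{\lambda}=\frac{2(2-p)}{\lambda}=2\nu.$$
This proves the first assertion, and Markov's inequality bounds $Q_n(|S_n|>Kn^\nu)$ by a multiple of $K^{-2}$. Summing the bound on $Q_n(S_n=x)$ over $|x|<n^\nu/K$ bounds $\limsup_nQ_n(|S_n|<n^\nu/K)$ by a multiple of $K^{-d}$.\qed

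\section{Proof of Theorem~\ref{clt}}
When $\eps=0$ the coupling tends to zero, and this allows us to let the ratios $R_k$ grow. Choose a constant $C_1$ such that $\eta_k\le\bar\eta_k:=C_1\beta\sigma_k^{-\lambda}$ in every hierarchy. Fix an odd $R_0\ge R_*$ so large that the factor $\log R+O(1)$ in Lemma~\ref{flow} is at least $1$ for all $R\ge R_0$. By \eqref{start} we may take $\beta$ so small that $\bar\eta_0\le\eta_*(R_0)$.

Having constructed the scale $\ell_{k+1}$, put $R_{k+1}=R_k+2$ if
$$\bar\eta_{k+1}\le\min\big\{\eta_*(R_k+2),\,(R_k+2)^{-5}\big\},$$
and $R_{k+1}=R_k$ otherwise. By Lemma~\ref{flow}, $\sigma_k^\lambda$ increases by at least $c\beta$ at each step. So $\bar\eta_k$ decreases, the condition $\bar\eta_k\le\eta_*(R_k)$ is preserved, and the hierarchy is infinite. Moreover $\bar\eta_k\to0$. Hence $R_k\to\infty$, and $R_k^5\eta_k\le1$ for all large $k$. Summing the increments in Lemma~\ref{flow} gives
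\begin{equation}\label{lograte}
d^{\lambda/2}\sigma_k^\lambda\sim\kappa\beta\sum_{i<k}\log R_i\sim\kappa\beta\log\ell_k .
\end{equation}

For large $n$ choose $k$ with $\ell_{k+1}\le n<\ell_{k+2}$. Then $j=\lfloor n/\ell_k\rfloor$ lies between $R_k$ and $R_k(R_k+2)$. So $j\to\infty$ and $j^2\eta_k\to0$ as $n\to\infty$. Since $R_k\le R_0+2k$ and $\log\ell_k\ge k$, we also have $\log n\sim\log\ell_k$. Lemma~\ref{full} and \eqref{lograte} now give
$$E_n|S_n|^2\sim d\sigma_k^2n\sim n(\kappa\beta\log n)^{2/\lambda},$$
together with the convergence of $S_n/(\sigma_k\sqrt n)$ to the standard normal law.\qed

\end{document}
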